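# A short proof of global regularity for barely supercritical wave equations in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Roy proved that smooth solutions of $u_{tt}-\Delta u+u^5\log^c\log(10+u^2)=0$ in $\mathbb R^{1+3}$ are global, with uniformly bounded second-order Sobolev norms, when $0<c<8/225$. We give a short proof that works for all $c<2/5$. It rests on one local inequality, summed first along a light cone and then over a grid of cubes. The only other ingredients are local existence, linear estimates, the energy identity and the classical Morawetz inequality. A brief further argument replaces the double logarithm by a single logarithm, still without symmetry assumptions.

## 1. Introduction

We consider real solutions of
$$u_{tt}-\Delta u+f(u)=0,\qquad f(u)=u^5g(u),\qquad (u,u_t)|_{t=0}=(u_0,u_1) \tag{1}$$
on $\mathbb R\times\mathbb R^3$. Throughout, $g$ is smooth, even and positive, and
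$$0\le sg'(s)\le g(s). \tag{2}$$
This holds for $g(s)=\log^c\log(10+s^2)$ and for $g(s)=\log^c(2+s^2)$ when $0\le c<2/5$. Indeed, $sg'/g$ is at most $2c/(\log 10\cdot\log\log 10)$ in the first case and at most $2c$ in the second. Write $\tilde H^2=\dot H^1\cap\dot H^2$, where $\dot H^1\subset L^6$ is the usual completion of $C_c^\infty(\mathbb R^3)$.

**Theorem 1.** *Suppose that $g(s)=o\big((\log\log s)^{2/5}\big)$ as $s\to\infty$. For all smooth $u_0,u_1$, problem (1) has a unique global smooth solution. If $\|u_0\|_{\tilde H^2}+\|u_1\|_{H^1}\le A$, then*
$$\|u\|_{L^\infty(\mathbb R;\tilde H^2)}+\|u_t\|_{L^\infty(\mathbb R;H^1)}\le M_0,$$
*where $M_0$ depends only on $A$ and $g$.*

The case $g(s)=\log^c\log(10+s^2)$ with $0<c<8/225$ is the main theorem of Roy [11].

### Previous results

For $g=1$, global regularity is due to Rauch [10] for small energy, Struwe [16] for radial data, and Grillakis [7] in general; see also Shatah and Struwe [13]. Bahouri and Gérard [1] proved a spacetime bound depending only on the energy $E$. Tao [17] obtained the explicit bound
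$$\|u\|_{L^4_tL^{12}_x}\le C(1+E)^{CE^{105/2}}.$$
Dodson [4] and Dodson and Looi [5] give other explicit bounds, which involve further norms of the solution.

For radial data, Tao [18] treated $g=\log(2+s^2)$, and Shih [14] treated powers of this logarithm up to $4/3$. Bulut and Dodson [2] treated a logarithmic factor in four dimensions under partial symmetry.

For (1) with unbounded $g$ and arbitrary data, Roy's theorem is the best result I know of, and I know of no proof of it other than his. That proof adapts [17]. Colombo and Haffter [3] used the same scheme for powers $5+\delta$, with $\delta$ depending on the size of the data. Roy [12] later proved global existence for the Klein–Gordon analogue of his equation when $c<1/6$.

### What is new

The main contribution is the proof of Theorem 1, given in Sections 2–4. It dispenses with the following parts of [11]:

- Littlewood–Paley theory, the inverse Sobolev inequality and Strichartz estimates near the forbidden endpoint;
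- mass concentration, its stability in time, and the choice of a smallest bubble;
- the decay of potential energy in cones, with its dilation identity and its pigeonholing of the flux;
- the case analysis of exceptional and lacunary intervals, and the final induction on time.

No large-data theorem for the quintic equation is assumed.

These steps are replaced by the following observation. Cut a light cone into slabs that carry the same small amount of the critical spacetime integral. Then *the thickness of each slab is bounded by the time integral of the potential energy in the preceding slab*; see (14). These bounds can be summed directly with Morawetz's inequality.

The method gives two further results. For $g=1$ it improves Tao's bound to $\exp(C(1+E)^5)$; see (15). It also gives the following theorem, proved in Section 5.

**Theorem 2.** *Theorem 1 remains true if $g(s)=o\big((\log s)^{2/5}\big)$. In particular, it holds for $f(u)=u^5\log^c(2+u^2)$ with $0<c<2/5$.*

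We do not reach the exponent $c=1$ known for radial data.

Several ideas are borrowed. Combining Kirchhoff's formula with Hardy's inequality on a cone goes back to the early work on the quintic equation [10, 16, 7]. From [17] we take the flux bound for the distant part of Duhamel's integral, the comparison of consecutive slabs, and the use of free waves from both ends of the time interval. Bounding $g(u)$ by $g(\sup|u|)$ and closing the estimate by slow growth follows [18, 11].

## 2. Standard facts

The letter $C$ and the symbol $\lesssim$ refer to absolute constants. Constants $C_A$ may depend on $A$ and $g$. No constant depends on the length of the time interval.

**Local theory** (see [15, Chapter I]). Data in $C_c^\infty$ give a smooth solution of (1) on a maximal interval $[0,T_*)$. If $T_*<\infty$, this solution is unbounded. Two smooth solutions whose data agree on a ball agree on the cone of dependence of that ball.

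Until the last paragraph of Section 4, $u$ is a nonzero solution with $C_c^\infty$ data, restricted to $[0,T]\times\mathbb R^3$ for some $T<T_*$. It is smooth and compactly supported there, so all its norms below are finite.

Let $F(s)=\int_0^s f$. By (2), $5s^4g\le f'\le 6s^4g$. Integrating $(sf)'=f+sf'$ then gives
$$6F(s)\le sf(s)=s^6g(s)\le 7F(s). \tag{3}$$

**Linear estimates.** Let $v$ be the free wave with the same data as $u$ at time $0$. Kirchhoff's formula says that $u=v-W(f(u))$, where
$$WH(t,x)=\frac1{4\pi}\int_{|y|<t}H(t-|y|,x+y)\,\frac{dy}{|y|}.$$
We use the Strichartz estimates [6, 8, 15]
$$\|WH\|_{L^4_{t,x}}\lesssim\|H\|_{L^{4/3}_{t,x}}, \tag{4}$$
$$\|w\|_{L^8_{t,x}}+\|w\|_{L^4_tL^{12}_x}\lesssim\|\nabla_{t,x}w(t_0)\|_{L^2}+\|w_{tt}-\Delta w\|_{L^1_tL^2_x}. \tag{5}$$
The second holds on any time interval containing $t_0$. We also use Hardy's inequality $\int\phi^2|y|^{-2}\le4\int|\nabla\phi|^2$ on $\mathbb R^3$ and the embeddings $\dot H^1\subset L^6$ and $\tilde H^2\subset L^\infty$.

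**Energy and flux.** The density $e=\frac12|\nabla_{t,x}u|^2+F(u)$ satisfies $e_t=\operatorname{div}(u_t\nabla u)$, so $E=\int e\,dx$ is constant. Fix $(t,x)$ and put
$$\phi(y)=u\big(\max(t-|y|,0),\,x+y\big).$$
This function is Lipschitz and compactly supported. Integrating the energy identity over the backward cone from $(t,x)$ gives
$$\int_{|y|<t}\Big(\tfrac12|\nabla\phi|^2+F(\phi)\Big)dy=\int_{|y|<t}e(0,x+y)\,dy.$$
For $|y|>t$ we have $\phi(y)=u_0(x+y)$. Hence
$$\int_{\mathbb R^3}\Big(\tfrac12|\nabla\phi|^2+F(\phi)\Big)dy\le E. \tag{6}$$

**Morawetz's inequality** [9]. For every $x_0\in\mathbb R^3$,
$$\int_0^T\!\!\int\frac{F(u)}{|x-x_0|}\,dx\,dt\le E. \tag{7}$$
To recall the proof, put $r=|x-x_0|$ and multiply (1) by $u_r+u/r$. Integration by parts gives
$$-\frac d{dt}\int u_t\Big(u_r+\frac ur\Big)dx=\int\frac{|\nabla u|^2-u_r^2+uf(u)-2F(u)}{r}\,dx+2\pi u(t,x_0)^2.$$
By (3), the right side is at least $4\int F(u)/r$. The integral on the left has absolute value at most $E$, because $\|u_r+u/r\|_2=\|u_r\|_2$. Integrating in time proves (7).

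## 3. The spacetime bound

This section uses no growth assumption on $g$ beyond (2). Set
$$M=\max_{[0,T]\times\mathbb R^3}|u|,\qquad G=\max(1,g(M)),\qquad B=1+7E\sqrt G,$$
$$\rho=u^2\sqrt{g(u)},\qquad h=2\sqrt G\,v^2,\qquad \mu(\Omega)=\int_\Omega\rho^4\,dx\,dt.$$
When $g=1$, $\mu(\Omega)$ is simply $\int_\Omega u^8$.

By (3), $\rho^3\le7\sqrt G\,F(u)$. Energy conservation, (6) and (7) therefore give
$$\int\rho^3(t,x)\,dx\le B,\qquad \int_{|y|<t}\rho^3(t-|y|,x+y)\,dy\le B,\qquad \int_0^T\!\!\int\frac{\rho^3}{|x-x_0|}\,dx\,dt\le B. \tag{8}$$
By (5),
$$\int_0^T\!\!\int h^4\,dx\,dt\lesssim G^2E^4\le B^4. \tag{9}$$

**Proposition 3.** $\ \mu([0,T]\times\mathbb R^3)\le\exp(CB^5)$.

### The local inequality

For $r>0$, define the *$r$-past* of a set $\Omega\subset[0,T]\times\mathbb R^3$ to be the set of points $(t-|y|,x+y)$ with $(t,x)\in\Omega$ and $|y|<\min(r,t)$.

**Lemma 4.** *There is an absolute constant $C_0\ge1$ with the following property. If $\Omega,\Omega'\subset[0,T]\times\mathbb R^3$ are Borel sets and $\Omega'$ contains the $r$-past of $\Omega$, then*
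$$\mu(\Omega)\le C_0\Big(\int_\Omega h^4+\frac{B^2}r\int_\Omega\rho^3+B^4\mu(\Omega')^3\Big). \tag{10}$$

*Proof.* Fix $(t,x)$ and let $\phi$ be as in (6). By Kirchhoff's formula and Hölder's inequality,
$$4\pi|u-v|(t,x)\le\Big(\int\frac{\phi^2}{|y|^2}\Big)^{1/4}\Big(\int\phi^6g(\phi)\Big)^{1/4}\Big(\int_{|y|<t}\frac{\phi^6g(\phi)^{3/2}}{|y|}\Big)^{1/2}.$$
The first integral is at most $8E$, by Hardy's inequality and (6). The second is at most $7E$, by (3) and (6). The third equals $4\pi W(\rho^3)(t,x)$. Thus $|u-v|^2\le E\,W(\rho^3)$, and so
$$\rho\le\sqrt G\,u^2\le h+B\,W(\rho^3). \tag{11}$$

By the second bound in (8), the region $|y|\ge r$ contributes at most $B/r$ to $W(\rho^3)$. Hence, on $\Omega$,
$$\rho\le h+\frac{B^2}r+B\,W(\mathbf 1_{\Omega'}\rho^3).$$
Where $\rho\le2B^2/r$, we have $\rho^4\le2B^2\rho^3/r$. At the other points of $\Omega$, we have $\rho\le2h+2B\,W(\mathbf 1_{\Omega'}\rho^3)$. Finally, (4) gives
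$$\|W(\mathbf 1_{\Omega'}\rho^3)\|_{L^4}^4\lesssim\|\mathbf 1_{\Omega'}\rho^3\|_{L^{4/3}}^4=\mu(\Omega')^3.$$
Integrating $\rho^4$ over the two parts of $\Omega$ proves (10). $\square$

Fix an absolute constant $0<\varepsilon\le10^{-4}/C_0$, and put
$$\eta=\varepsilon B^{-2},\qquad L=2C_0\varepsilon^{-1}B^5,\qquad\theta=\tfrac12e^{-L}. \tag{12}$$
If $\mu(\Omega')\le2\eta$, then $C_0B^4\mu(\Omega')^2\le4C_0\varepsilon^2\le\varepsilon$. In that case (10) gives
$$\mu(\Omega)\le C_0\int_\Omega h^4+\frac{C_0B^2}r\int_\Omega\rho^3+\varepsilon\,\mu(\Omega'). \tag{13}$$

### Summing along a cone

**Lemma 5.** *Suppose that $0<R\le t_0\le T$ and $\int_{[t_0-R,t_0]\times\mathbb R^3}h^4\le\varepsilon\eta$. Then, for every $x_0$,*
$$\mu\big([t_0-\theta R,t_0]\times\{|x-x_0|\le\theta R\}\big)\le\eta.$$

*Proof.* Put $a=\theta R$. For $0\le s\le R$, consider the truncated cone
$$K_s=\{(t,x):\ t_0-s\le t\le t_0,\ \ |x-x_0|\le a+t_0-t\}.$$
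It suffices to show that $\mu(K_a)\le\eta$, and we may assume $\mu(K_R)>\eta$. Choose $0=s_0<s_1<\dots<s_n=R$ so that the slabs $\Omega_j=K_{s_j}\setminus K_{s_{j-1}}$ satisfy $\mu(\Omega_j)=\eta$ for $j<n$ and $\mu(\Omega_n)\le\eta$.

For $1\le j<n$, the set $\Omega_j\cup\Omega_{j+1}$ contains the $(s_{j+1}-s_j)$-past of $\Omega_j$. So (13) gives
$$\eta\le C_0\varepsilon\eta+\frac{C_0B^2}{s_{j+1}-s_j}\int_{\Omega_j}\rho^3+2\varepsilon\eta.$$
Since $(C_0+2)\varepsilon\le\frac12$, it follows that
$$s_{j+1}-s_j\le\frac{2C_0B^2}\eta\int_{\Omega_j}\rho^3. \tag{14}$$

On $\Omega_j$ we have $|x-x_0|\le a+s_j$. Divide (14) by $a+s_j$, sum over $j$, and use the third bound in (8):
$$\log\frac{a+R}{a+s_1}\le\sum_{j=1}^{n-1}\frac{s_{j+1}-s_j}{a+s_j}\le\frac{2C_0B^2}\eta\int_{K_R}\frac{\rho^3}{|x-x_0|}\le\frac{2C_0B^3}\eta=L.$$
Thus $a+s_1\ge e^{-L}R=2a$. Hence $s_1\ge a$, and $\mu(K_a)\le\mu(K_{s_1})=\eta$. $\square$

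### Summing over cubes

*Proof of Proposition 3.* Let $\tilde v$ be the free wave with the same data as $u$ at time $T$, and put $\tilde h=2\sqrt G\,\tilde v^2$. The function $u(T-t,x)$ is a solution with the same $E$ and $M$. So (9), (13) and Lemma 5 also hold with time reversed and $\tilde h$ in place of $h$.

By (9) and (12), we can divide $[0,T]$ into $O(B^6)$ intervals $I$ such that
$$\int_{I\times\mathbb R^3}(h^4+\tilde h^4)\le\varepsilon\eta.$$
Fix one such interval and call its length $2R$. Put $r=R/\lceil2/\theta\rceil$, so that $\theta R/3\le r\le\theta R/2$. Tile each half of $I\times\mathbb R^3$ by spacetime cubes of side $r$.

For a cube $Q=[t_0-r,t_0]\times\big(x_0+[-\frac r2,\frac r2]^3\big)$ in the later half, let
$$Q'=[t_0-2r,t_0]\times\{|x-x_0|\le2r\}.$$
This set contains the $r$-past of $Q$. Since $[t_0-R,t_0]\subset I$ and $2r\le\theta R$, Lemma 5 gives $\mu(Q')\le\eta$. So (13) applies to $Q$ and $Q'$. For a cube in the earlier half, do the same with time reversed. In both cases,
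$$\mu(Q)\le C_0\int_Q(h^4+\tilde h^4)+\frac{C_0B^2}r\int_Q\rho^3+\varepsilon\,\mu(Q').$$

Each $Q'$ lies in $I\times\mathbb R^3$, and also in the cube of side $5r$ concentric with $Q$. So almost every point lies in at most $5^4$ of the sets $Q'$. Summing over $Q$ and using the first bound in (8), we get
$$\mu(I\times\mathbb R^3)\le C_0\varepsilon\eta+\frac{2C_0B^3R}r+5^4\varepsilon\,\mu(I\times\mathbb R^3).$$
Since $5^4\varepsilon\le\frac12$, this gives $\mu(I\times\mathbb R^3)\lesssim B^3/\theta$. The sum over all the intervals is $O(B^9e^L)$, which is at most $\exp(CB^5)$. $\square$

## 4. Proof of Theorem 1

**The $L^4_tL^{12}_x$ norm.** Let $\delta>0$ be a small absolute constant. By Proposition 3, we can divide $[0,T]$ into at most $\exp(CB^5)$ intervals $J$ with $\|\rho\|_{L^4(J\times\mathbb R^3)}\le\delta/B$. For $t\in J=[t_1,t_2]$, let $Y(t)=\|u\|_{L^4([t_1,t];L^{12})}$. Since $|f(u)|\le\sqrt G\,\rho\,|u|^3$, estimate (5) and Hölder's inequality give
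$$Y\lesssim E^{1/2}+\sqrt G\,\frac\delta B\,Y^3\le E^{1/2}+\delta E^{-1}Y^3.$$
The function $Y$ is continuous and $Y(t_1)=0$. So $Y\lesssim E^{1/2}$ on $J$ if $\delta$ is small enough. Summing over the intervals and using $GE^2\le B^2$, we obtain
$$G\int_0^T\|u(t)\|_{L^{12}}^4\,dt\le\exp(CB^5). \tag{15}$$

**The $\tilde H^2\times H^1$ norm.** Let $Z(t)=\|\nabla_{t,x}u(t)\|_{H^1}$, which is comparable to $\|u(t)\|_{\tilde H^2}+\|u_t(t)\|_{H^1}$. Since $|f(u)|\le G|u|^5$ and $|f'(u)|\le6Gu^4$,
$$\|f(u)\|_{H^1}\lesssim G\|u\|_{L^{12}}^4\big(\|u\|_{L^6}+\|\nabla u\|_{L^6}\big)\lesssim G\|u\|_{L^{12}}^4\,Z.$$
The linear energy inequality reads $Z(t)\le Z(0)+\int_0^t\|f(u)\|_{H^1}$. Sobolev embedding, Gronwall's inequality and (15) now give
$$M\lesssim\sup_{[0,T]}Z\lesssim A\exp\exp(CB^5). \tag{16}$$

**Closing the estimate.** Sobolev embedding gives $E\le C_A$, so $B\le C_A\sqrt G$. Hence
$$M\le C_A\exp\exp\big(C_A\max(1,g(M))^{5/2}\big).$$
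By hypothesis, $g(M)^{5/2}=o(\log\log M)$. The right side is therefore $o(M)$ as $M\to\infty$, which forces $M\le C_A$. Then $B\le C_A$, and (16) gives $\sup_{[0,T]}Z\le C_A$.

These bounds do not depend on $T<T_*$, so $T_*=\infty$. Negative times follow by time reversal. This proves the theorem for $C_c^\infty$ data.

**General smooth data.** Take $\chi\in C_c^\infty$ equal to $1$ on the unit ball. For $n\ge1$, let $u^n$ be the global solution with data $\chi(\cdot/n)(u_0,u_1)$. For $m\ge n$, we have $u^m=u^n$ on $\{|x|+|t|<n\}$. These solutions therefore define a global smooth solution $u$, which is unique by the local theory.

If the original data have norm at most $A$, then by Hardy's inequality the truncated data have norm at most $CA$, uniformly in $n$. So the $H^1$ norm of $\nabla_{t,x}u(t)$ on $\{|x|<n-|t|\}$ is at most $C_A$. Letting $n\to\infty$ completes the proof. $\square$

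## 5. A single logarithm: proof of Theorem 2

The growth assumption on $g$ was used only to bound $M$. It therefore suffices to prove, in the setting of Section 3, that
$$M\le\exp\big(C_AG^{5/2}\big). \tag{17}$$
Indeed, if $g(s)^{5/2}=o(\log s)$, then (17) forces $M\le C_A$, and the rest of Section 4 applies unchanged.

**A cylinder of small measure.** The linear energy identity and Sobolev embedding give
$$\|v(t)\|_{L^8}+\|v(t)\|_{L^\infty}\le D:=C(1+A).$$
Put $R=\kappa G^{-3}$, where $\kappa>0$ is small depending on $A$, $g$ and $\varepsilon$. Since $B\le C_A\sqrt G$, the integral of $h^4$ over any time slab of length $R$ is at most $16G^2D^8R\le\varepsilon\eta$.

Let $m(t)=\max_{[0,t]\times\mathbb R^3}|u|$. For $t\le\min(R,T)$, Kirchhoff's formula gives
$$m(t)\le D+R^2G\,m(t)^5\le D+\kappa^2m(t)^5.$$
By continuity, $m(t)\le2D$ for these $t$ if $\kappa$ is small. If $M\le2D$, then (17) holds. Otherwise $M=|u(t,x)|$ at some point with $t>R$. Put $r=\theta R$. Lemma 5 gives
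$$\mu\big([t-r,t]\times\{x':|x'-x|\le r\}\big)\le\eta. \tag{18}$$

**The value at the maximum.** Let $\phi$ be as in (6) for this point $(t,x)$, and put
$$N(s)=\int_{|y|<\min(s,t)}|f(\phi(y))|\,dy.$$
Since $|y|^{-1}=\int_{|y|}^\infty s^{-2}\,ds$, Kirchhoff's formula gives
$$M\le D+\int_0^\infty N(s)\,\frac{ds}{s^2}. \tag{19}$$
We claim that, with constants independent of $\varepsilon$,
$$\text{(a) } N(s)\lesssim GM^5s^3,\qquad \text{(b) } N(s)\lesssim E^{5/6}G^{1/6}s^{1/2},\qquad \text{(c) } N(s)\lesssim\varepsilon^{1/2}G^{-1/4}s^{1/2}\ \text{ for } s\le r.$$

Bound (a) is immediate. Bound (b) follows from Hölder's inequality, (3) and (6).

For (c), fix $|y|<s$ and apply the inequality
$$\sup_{[t-s,t]}|\psi|\le\int_{t-s}^t\Big(\frac{|\psi|}s+|\psi'|\Big)d\tau$$
to $\psi(\tau)=f(u(\tau,x+y))$. Since $|f(u)|=\rho^2|u|$ and $|f'(u)|\le6\rho^2$, integration in $y$ gives
$$N(s)\le6\int_{t-s}^t\int_{|y|<s}\rho^2\Big(\frac{|u|}{|y|}+|u_t|\Big)dy\,d\tau\lesssim\eta^{1/2}(sE)^{1/2}.$$
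Here $\rho$, $u$ and $u_t$ are evaluated at $(\tau,x+y)$. The last step uses the Cauchy–Schwarz inequality, (18), Hardy's inequality and conservation of energy. Since $\eta E\le\varepsilon G^{-1/2}$, this proves (c).

Put $s_*=\varepsilon^{1/5}G^{-1/2}M^{-2}$. In (19), use (a) for $s\le\min(s_*,r)$, (c) for $s_*<s\le r$, and (b) for $s>r$. This gives
$$M\le D+C\varepsilon^{2/5}M+CE^{5/6}G^{1/6}r^{-1/2},$$
with $C$ independent of $\varepsilon$. Choose the absolute constant $\varepsilon$ so small that also $C\varepsilon^{2/5}\le\frac12$, and absorb the middle term. By (12),
$$r^{-1}=2e^L\kappa^{-1}G^3\le\exp\big(C_AG^{5/2}\big).$$
This proves (17), and with it Theorem 2. $\square$
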